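\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Infinite Gap Waves]{Infinite Gap Waves:\\ Stability under Localized Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isospectral torus, Szeg\H{o} asymptotics, nonlinear Schr\"odinger equation, Korteweg--de Vries equation, orbital stability}
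\subjclass[2020]{35Q55, 35Q53, 37K45, 34L40}

\begin{abstract}
Let $V_0\in H^\sigma(\bbR/\bbZ)$, $\sigma>\frac12$, and let $\calT$ be its isospectral torus, which is typically infinite dimensional. For every $u_0\in L^2(\bbR)$, we prove that the defocusing cubic Schr\"odinger equation has a global solution with $q(0)=V_0+u_0$, and that
\[
\sup_{t\in\bbR}\int_\bbR\,\inf_{W\in\calT}\|q(t)-W\|_{L^2(x,x+1)}^2\,dx\le C\|u_0\|_2^2
\]
For the Korteweg--de Vries equation, the same bound holds in $H^{-1}$ around every smooth periodic solution. With perturbations in $L^p$, $p<2$, we also treat almost periodic waves with Cantor spectrum, including the small analytic quasiperiodic KdV solutions. The proof combines Szeg\H{o} limits at one energy from each gap into a conserved distance.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Consider a closed subset of the line of the form
\begin{equation}
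\fre=\bbR\setminus\bigcup_j\,(\alpha_j,\beta_j)
\end{equation}
where the intervals $[\alpha_j,\beta_j]$ are bounded and pairwise disjoint. The open intervals are the gaps, and we are interested in the case where there are infinitely many. Such sets occur as spectra of the selfadjoint Dirac operators with eigenvalue equation
\begin{equation}\label{dirac}
\Psi'=\begin{pmatrix}-iz&q\\ \bar q&iz\end{pmatrix}\Psi
\end{equation}
For bounded $q$ and $\Ima z>0$, let $\Psi^\pm$ be the solutions that are $L^2$ near $\pm\infty$. The Weyl functions
\begin{equation}
f_-(x,z)=\Psi^-_2/\Psi^-_1,\qquad f_+(x,z)=\Psi_1^+/\Psi_2^+
\end{equation}
take values in the unit disk. The isospectral torus, $\calT_\fre$, consists of the bounded $q$ whose spectrum is contained in $\fre$ and which are reflectionless on $\fre$, meaning that $f_+(0,E+i0)=\overline{f_-(0,E+i0)}$ for a.e.\ $E\in\fre$. A bounded periodic $q$ always lies in the torus of its own spectrum.

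The spectrum of \eqref{dirac} is preserved by the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iq_t=-q_{xx}+2|q|^2q
\end{equation}
We ask whether a solution that starts from a point of $\calT_\fre$ plus a decaying function stays near $\calT_\fre$ forever. With no gaps, $\calT_\fre=\{0\}$, and conservation of $\int|q|^2dx$ gives the answer. With the single gap $(-1,1)$, the torus is the circle of unimodular constants, and one has a theorem of Zhidkov \cite{Zh}.

\begin{theorem}[\cite{Zh}]\label{T1.1}
For each $\eps>0$, there is $\delta>0$ so that the solution of \eqref{nls} with $\|q(0)-1\|_{H^1}<\delta$ has the form $q=(1+\rho)e^{i\theta}$, where $\|\rho(t)\|_{H^1}+\|\theta_x(t)\|_2<\eps$ for all $t$.
\end{theorem}

Only $\theta_x$ is controlled, so $q(t)$ may be close to different points of the torus in different places. The same drift appears in the long-time asymptotics of rapidly decaying perturbations of finite gap solutions \cite{KT,MT}. We therefore work with the local distance
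\begin{equation}
\dist_x(q,\calT_\fre)=\inf_{W\in\calT_\fre}\|q-W\|_{L^2(x,x+1)}
\end{equation}

The classical stability theory of periodic waves requires the perturbation to be periodic as well; see, for example, \cite{McK,ND,GP}. Benjamin \cite{Be} raised the nonperiodic question for the Korteweg--de Vries equation (KdV)
\begin{equation}\label{kdv}
Q_t=-Q_{xxx}+6QQ_x
\end{equation}
The orbital stability theorems for localized perturbations that we have found in the literature all concern a single traveling wave. Besides Theorem~\ref{T1.1} and the low regularity conserved energies of Koch--Liao \cite{KL}, there are the results of Bukieda--Gar\'enaux--de Rijk \cite{BGR} on Klein--Gordon plane waves and, closest to this paper, the recent theorem of Bukieda--de Rijk \cite{BR} on the cnoidal waves of KdV. A cnoidal wave has one open gap, whereas a generic periodic solution has all its gaps open.

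Our aim is to handle infinitely many gaps. Let $\gamma_j$ be the length of the $j$th gap, $m_j$ its midpoint, and $d_{jk}$ its distance from the $k$th gap. In the spirit of Craig \cite{Cr}, put
\begin{equation}
K_j=\prod_{k\ne j}\Bigl(1+\frac{\gamma_k}{d_{jk}}\Bigr)^{1/2}
\end{equation}
The central result is the following.

\begin{theorem}\label{T1.2}
Suppose that $\fre$ and $p$ obey one of the conditions
\begin{itemize}
\item[(a)] $p=2$, and
\begin{equation}
\sum_j\gamma_j<\infty,\qquad \inf_{j\ne k}d_{jk}>0
\end{equation}
\item[(b)] $1\le p<2$, $\fre$ has positive upper Lebesgue density at each of its points, and
\begin{equation}\label{condb}
\sum_j\gamma_j^{2-p}K_j^L<\infty\quad\text{for every }L
\end{equation}
\end{itemize}
Then each $V_0\in\calT_\fre$ is the initial value of a bounded continuous solution $V$ of \eqref{nls}, with $V(t)\in\calT_\fre$, that has the following property. For every $u_0\in L^2\cap L^p$, there is a unique solution $q=V+u$ with $u(0)=u_0$ and $u\in C(\bbR;L^2)\cap L^4_{\rm loc}(\bbR;L^\infty)$, and
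\begin{equation}\label{main}
\sup_{t\in\bbR}\int_\bbR\dist_x(q(t),\calT_\fre)^2\,dx\le C\bigl(\|u_0\|_2^2+\|u_0\|_p^p\bigr)
\end{equation}
The bound also holds with the integral replaced by $\sup_x$. The constant depends only on $\fre$ and $p$.
\end{theorem}

There is no smallness assumption on $u_0$, and (b) allows Cantor sets. Periodic potentials fall under (a), which gives:

\begin{corollary}\label{C1.3}
Let $V$ be the periodic solution of \eqref{nls} with initial value $V_0\in H^\sigma(\bbR/\bbZ)$, $\sigma>\frac12$. For every $u_0\in L^2(\bbR)$, the solution with initial value $V_0+u_0$ is global and obeys \eqref{main} with $p=2$. Here $\calT_\fre$ is the set of $1$-periodic potentials isospectral to $V_0$.
\end{corollary}

Even global existence seems to be new in this class. The problem with periodic plus decaying data was studied locally in time in \cite{CHKP}, and Klaus--Kunstmann \cite{KK} obtained global solutions in $H^1(\bbR)+H^\sigma(\bbR/\bbZ)$, $\sigma>\frac32$.

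For KdV, let $\frf$ be the spectrum of $-d^2/dx^2+Q_0$. Let $\calT(Q_0)$ be the set of bounded real potentials whose Schr\"odinger operators have spectrum in $\frf$ and are reflectionless on $\frf$. We write $H^\infty=\bigcap_kH^k(\bbR)$, and $H^{-1}(I)$ for the dual of $H_0^1(I)$.

\begin{theorem}\label{T1.4}
Let $Q_0$ be real, and assume one of the following.
\begin{itemize}
\item[(i)] $Q_0$ is smooth and periodic, $p=2$, and $\|\cdot\|$ is the norm of $H^{-1}(\bbR)$.
\item[(ii)] $Q_0$ is a small analytic quasiperiodic function with Diophantine frequency, as in Example~\ref{E5.3}, $1\le p<2$, and $\|\cdot\|$ is the norm of $L^p(\bbR)$.
\end{itemize}
For each $M$, there is $C$ so that for all real $U_0\in H^\infty$ with $\|U_0\|\le M$, the solution of \eqref{kdv} with $Q(0)=Q_0+U_0$ obeys
\begin{equation}\label{mainkdv}
\sup_{t\in\bbR}\int_\bbR\,\inf_{W\in\calT(Q_0)}\|Q(t)-W\|_{H^{-1}(x,x+1)}^2\,dx\le C\|U_0\|^p
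\end{equation}
\end{theorem}

The solution meant is the one that is bounded on bounded time intervals; it is unique by Chapouto--Killip--Vi\c{s}an \cite{CKV}. In case (i), Laurens \cite{La} has shown that the flow extends continuously to $Q_0+H^{-1}(\bbR)$. By Fatou's lemma, \eqref{mainkdv} then holds for all $U_0\in H^{-1}(\bbR)$ of norm at most $M$.

Our starting point is the proof of Szeg\H{o} asymptotics beyond the Szeg\H{o} class by Christiansen--Simon--Zinchenko \cite{CSZ}. At a nonreal energy, they write the perturbed transfer matrices in a frame of solutions for a point of the torus. By Coffman's discrete form \cite{Co} of the Hartman--Wintner theorem \cite{HW}, an $\ell^2$ perturbation can then spoil the asymptotics only through a diagonal term linear in the perturbation. In \cite{CSZ}, that term is assumed to be conditionally summable. We instead take one energy from each gap, with weights for which the linear terms cancel the linear part of $\int(|q|^2-|V|^2)\,dx$. What remains, after a correction by winding numbers, is conserved and is exactly the square of an $L^2$ norm.

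The main difficulty is that solutions in the $j$th gap separate only at a rate of about $\gamma_j$. No perturbation is small relative to all these rates, and it may put many eigenvalues in the narrow gaps. So we need a version of the argument of \cite{CSZ} that is valid for large perturbations and can be summed over $j$.

Several other ideas are borrowed. Cancellation of linear terms underlies the sum rules of Killip \cite{Ki} and Damanik--Killip--Simon \cite{DKS}, and one auxiliary point per gap is central to Yuditskii's finite gap Killip--Simon theorem \cite{Yu}. Perturbation determinants serve as low regularity conserved quantities in \cite{KVZ,KL}. The variables $(p_j,\varphi_j)$ of Section~\ref{s2} are of the kind used for Neumann systems by Moser \cite{Mo} and Previato \cite{Pr}.

We do not know if there is a stability theorem for $L^2$ perturbations when $\fre$ is a Cantor set. Nor do we prove bounds uniform in time in stronger Sobolev norms.

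\begin{remark}
The term $\|u_0\|_2^2$ in \eqref{main} cannot be reduced. Take $u_0=e^{i\xi x}\chi(x)$ with $\chi\in C_c^\infty$. Since $\calT_\fre$ is compact in $L^2(x,x+1)$, the integral at $t=0$ has lower limit at least $\|\chi\|_2^2$ as $\xi\to\infty$.
\end{remark}

\section{The Isospectral Torus}\label{s2}

From now on, $\fre$ obeys (a) or (b). In either case, $\fre$ has positive upper density at each of its points and $\sum_j\gamma_jK_j^L<\infty$ for all $L$. Put $\Gamma=\sum_j\gamma_j$. Let $\fre_N$ be obtained from $\fre$ by filling in all but the first $N$ gaps, and let $\calT_N=\calT_{\fre_N}$. Constants $C$ may depend on $\fre$ and $p$, but never on $N$. This section introduces coordinates on $\calT_N$ with bounds uniform in $N$.

We first recall how a point $W\in\calT_\fre$ is labeled. At $x=0$, the functions $\Phi_\pm=(1+f_\pm)/(1-f_\pm)$ have positive real part and tend to $1$ as $z\to i\infty$. Their sum is positive a.e.\ on $\fre$, and its reciprocal is analytic and imaginary on the gaps. The exponential Herglotz representation gives
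\begin{equation}\label{prod}
\Phi_++\Phi_-=2\prod_j\frac{\sqrt{(z-\alpha_j)(z-\beta_j)}}{z-\mu_j},\qquad\mu_j\in[\alpha_j,\beta_j]
\end{equation}
If $\mu_j$ is in the open gap, it is a pole of exactly one of $\Phi_\pm$. The $\mu_j$, together with these signs, form the divisor of $W$. By Poltoratski--Remling \cite{PR}, a measure that is reflectionless on $\fre$ has no singular part on the points of positive upper density of $\fre$. This applies to the measure of \eqref{prod}, whose absolutely continuous part is shared equally by $\Phi_+$ and $\Phi_-$. So the divisor determines $f_\pm$, and hence $W$, by the Borg--Marchenko theorem \cite{CG}.

Now fix $N$, and let indices run from $1$ to $N$. Put
\begin{equation}
R(z)=\prod_j(z-\alpha_j)(z-\beta_j)
\end{equation}
Let $r=\sqrt R$, with $r\sim z^N$ in the upper half-plane, continued through the gaps. For a polynomial $B$, write $B^\#(z)=\overline{B(\bar z)}$. Let $\calP$ be the set of pairs $(P,B)$, where $P$ is real and monic of degree $N$ with one zero in each gap, $\deg B\le N-1$, and
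\begin{equation}\label{pell}
P^2-BB^\#=R
\end{equation}
Since $R$ has simple zeros, \eqref{pell} forces $P\ne0$ on $\fre_N$. Thus $\calP$ is compact, and it is open in the set of all solutions of \eqref{pell} with these degrees.

Along with NLS, we use the modified KdV equation for real $q$,
\begin{equation}\label{mkdv}
q_t=-q_{xxx}+6q^2q_x
\end{equation}
Each of \eqref{nls} and \eqref{mkdv} is the compatibility condition of \eqref{dirac} with an equation
\begin{equation}\label{lax}
\Psi_t=\mathcal V\Psi
\end{equation}
Here $\mathcal V$ is polynomial in $z$ and in $q,q_x,q_{xx}$ and their conjugates, and lies in $\mathfrak{su}(1,1)$ for real $z$. For \eqref{mkdv} and real $z$, also $\mathcal V(-z)=\overline{\mathcal V(z)}$. We need the following part of classical finite gap theory.

\begin{theorem}[{\cite{Pr,DJ}, \cite[Ch.~3]{GH}}]\label{T2.1}
Every divisor occurs in $\calT_N$. The formulas
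\begin{equation}\label{weyl}
f_-=\frac B{P+r},\qquad f_+=\frac{B^\#}{P+r}
\end{equation}
at $x=0$ give a bijection between $\calT_N$ and $\calP$, and $W(0)=i\bar b$, where $b$ is the coefficient of $z^{N-1}$ in $B$. Each $W\in\calT_N$ is the initial value of a solution of \eqref{nls} that stays in $\calT_N$ and has bounded derivatives of all orders. Its Weyl function $f_-$ is the ratio $\Psi_2/\Psi_1$ for a joint solution of \eqref{dirac} and \eqref{lax}. For real $W$, the same is true of \eqref{mkdv}.
\end{theorem}

To match this with the usual description, write $\Phi_\mp=(r\pm iS)/F$ with $F=\prod(z-\mu_j)$ and $S$ a real polynomial. If $\widetilde F=(R+S^2)/F$, then $P=\frac12(\widetilde F+F)$ and $B=\frac12(\widetilde F-F)+iS$.

For $|\omega|=1$, define the real monic polynomial
\begin{equation}
F_\omega=P-\tfrac12(\omega B+\bar\omega B^\#)
\end{equation}
On $\fre_N$, we have $|B|\le|P|$, so $F_\omega$ has one zero in each closed gap. Comparing the sums of the zeros of $F_\omega$ and $F_{-\omega}$ yields
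\begin{equation}\label{sup}
\|W\|_\infty\le\Gamma/2,\qquad W\in\calT_N
\end{equation}
We will often use that if $t\in[\alpha_j,\beta_j]$ and $t_k\in[\alpha_k,\beta_k]$, then
\begin{equation}\label{ratio}
K_j^{-1}\le\frac{\prod_{k\ne j}|t-t_k|}{\rho_j(t)}\le K_j,\qquad
\rho_j(t)=\prod_{k\ne j}|(t-\alpha_k)(t-\beta_k)|^{1/2}
\end{equation}

Pick real points $z_j$ with $|z_j-m_j|\le\gamma_j/4$, which we call nodes. As $r(z_j)$ is imaginary, $|f_-(z_j)|=1$. So we can define angles $\varphi_j$ by
\begin{equation}\label{angles}
B(z_j)=\bigl(P(z_j)+r(z_j)\bigr)e^{i\varphi_j}
\end{equation}

\begin{lemma}\label{L2.2}
The map $(P,B)\mapsto\varphi$ is a diffeomorphism of $\calP$ onto $(\bbR/2\pi\bbZ)^N$. If $Y(\varphi)$ denotes $W(0)$ in these coordinates, then
\begin{equation}\label{lip}
\Bigl|\frac{\partial Y}{\partial\varphi_j}\Bigr|\le\Lambda_j,\qquad\Lambda:=\sum_j\Lambda_j<\infty
\end{equation}
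where the sequence $\Lambda_j$ depends only on $\fre$.
\end{lemma}

\begin{proof}
Let $(\dot P,\dot B)$ solve the linearization of \eqref{pell}, that is, $2P\dot P=B\dot B^\#+B^\#\dot B$. Then $\deg\dot P\le N-2$. The real polynomials
\begin{equation}
T=\dot B\dot B^\#-\dot P^2,\qquad A=\frac{\dot BB^\#-B\dot B^\#}{2i}
\end{equation}
have degree at most $2N-2$, and the coefficient of $z^{2N-2}$ in $T$ is $|\dot Y|^2$. On $\bbR$, we have $\dot B\bar B=P\dot P+iA$, and therefore
\begin{equation}\label{AT}
A^2+R\dot P^2=T|B|^2
\end{equation}
Thus $T\ge0$ on $\fre_N$, and $T\equiv0$ only if $(\dot P,\dot B)=0$. If $T\not\equiv0$, it has an even number of zeros in each closed gap. Differentiating \eqref{angles} gives $|\dot B-iB\dot\varphi_k|^2=\dot P^2$ at $z_k$, that is,
\begin{equation}\label{node}
T(z_k)-2A(z_k)\dot\varphi_k+|B(z_k)|^2\dot\varphi_k^2=0
\end{equation}
If $\dot\varphi=0$, then $T\equiv 0$, since otherwise it would have $2N$ zeros. So the solutions of the linearized equation form a space of dimension at most $N$. As \eqref{pell} consists of $2N$ real equations in $3N$ unknowns, $\calP$ is an $N$-dimensional manifold and our map is a local diffeomorphism. By compactness, it is onto.

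Suppose $(P,B)$ and $(P_1,B_1)$ have the same angles. The polynomial given on $\bbR$ by
\begin{equation}
|B-B_1|^2-(P-P_1)^2=2\bigl(PP_1-R-\Real(B\bar B_1)\bigr)
\end{equation}
has degree at most $2N-2$ and vanishes at every node. On $\fre_N$, $P$ and $P_1$ have the same sign, so $PP_1\ge R+|B||B_1|$ by the Schwarz inequality. Counting zeros as before, we see that the polynomial vanishes identically. The case of equality gives $B=B_1$ and $P=P_1$.

For \eqref{lip}, take the tangent vector with $\dot\varphi_j=1$ and $\dot\varphi_k=0$ for $k\ne j$. By \eqref{node} and the parity of the number of zeros,
\begin{equation}
T(z)=|\dot Y|^2\prod_{k\ne j}(z-z_k)(z-z_k'),\qquad z_k'\in[\alpha_k,\beta_k]
\end{equation}
and $T(z_j)\le2A(z_j)$. Use \eqref{ratio} on the left and partial fractions for $A/R$ on the right. Since $|R(z_j)|\le\frac14\gamma_j^2\rho_j(z_j)^2$,
\begin{equation}\label{pf}
\frac{|\dot Y|^2}{K_j^2}\le\frac{\gamma_j^2}2\sum_{R(E)=0}\frac{|A(E)|}{|R'(E)|\,|z_j-E|}
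\end{equation}
Let $E$ be an endpoint of the $k$th gap. Then $|R'(E)|=\gamma_k\rho_k(E)^2$ and $|P(E)|\le\gamma_kK_k\rho_k(E)$, while $|A(E)|=T(E)^{1/2}|P(E)|$ by \eqref{AT}. Moreover,
\begin{equation}
T(E)^{1/2}\le|\dot Y|K_k\rho_k(E)\cdot\begin{cases}1&k=j\\ \gamma_k/|z_j-E|&k\ne j\end{cases}
\end{equation}
We have $|z_j-E|\ge\gamma_j/4$, and also $|z_j-E|\ge d_{jk}$ if $k\ne j$. So \eqref{pf} implies
\begin{equation}
|\dot Y|\le\Lambda_j:=4\gamma_jK_j^4+4\sum_{k\ne j}\frac{\gamma_j\gamma_k}{d_{jk}}K_j^2K_k^2
\end{equation}
where we let $k$ run over all gaps of $\fre$. Finally, $2K_j^2K_k^2\le K_j^4+K_k^4$ and $\sum_{k\neq j}\gamma_k/d_{jk}\le K_j^2$ show that $\sum_j\Lambda_j\le8\sum_j\gamma_jK_j^6$.
\end{proof}

Let $\Pi(z)=\prod_j(z-z_j)$. Define real constants $c_j$ and real functions $p_j(\varphi)$ by
\begin{equation}\label{cp}
ic_j=\frac{r(z_j)}{\Pi'(z_j)},\qquad p_j=\frac{P(z_j)}{\Pi'(z_j)}
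\end{equation}
By \eqref{ratio},
\begin{equation}\label{cpbound}
|c_j|\le\tfrac12\gamma_jK_j,\qquad|p_j|\le\gamma_jK_j^2
\end{equation}

\begin{lemma}\label{L2.3}
The form $\sum_jp_j\,d\varphi_j$ is closed, and for a constant $c_*$,
\begin{equation}\label{HJ}
\bar Y=\sum_j(c_j-ip_j)e^{i\varphi_j},\qquad|Y|^2=2\sum_jp_jz_j+c_*
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}
\frac P\Pi=1+\sum_j\frac{p_j}{z-z_j},\qquad\frac B\Pi=\sum_j\frac{(p_j+ic_j)e^{i\varphi_j}}{z-z_j}
\end{equation}
The second formula and $\bar Y=-ib$ give the first part of \eqref{HJ}. Divide \eqref{pell} by $\Pi^2$ and expand at infinity. The $z^{-1}$ term shows that $\sum p_j$ is constant, and the $z^{-2}$ term gives the second part.

With $d$ denoting the differential on $\calP$, \eqref{pell} implies
\begin{equation}
\Xi(z):=\frac{dP\wedge dB}B=\frac{dB^\#\wedge dB}{2P}
\end{equation}
Since $P$ and $B$ have no common zero, $\Xi$ is a polynomial in $z$ of degree at most $N-2$. Hence $\sum_j\Xi(z_j)/\Pi'(z_j)=0$. By \eqref{angles}, this sum is $i\sum_jdp_j\wedge d\varphi_j$.
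\end{proof}

Now let $q$ be any continuous potential. For each $j$, take a solution of \eqref{dirac} at $z=z_j$ with $|\Psi_1|=|\Psi_2|\ne0$, and write $\Psi_2/\Psi_1=e^{i\varphi_j}$ and $|\Psi_1|=e^{\eta_j}$. Then
\begin{equation}\label{pruefer}
\varphi_j'=2z_j-2\Ima(qe^{i\varphi_j}),\qquad\eta_j'=\Real(qe^{i\varphi_j})
\end{equation}
Our basic object is
\begin{equation}\label{s}
s(x)=q(x)-Y(\varphi(x))
\end{equation}
It vanishes if $q\in\calT_N$ and the solutions are the $\Psi^-$. Expanding the square and using \eqref{HJ} and \eqref{pruefer}, we get
\begin{equation}\label{square}
|s|^2=|q|^2-2\sum_jc_j\eta_j'+\sum_jp_j(\varphi)\varphi_j'+c_*
\end{equation}

\begin{lemma}\label{L2.4}
Given $x_0$, let $W\in\calT_N$ be the potential with $f_-(x_0,z_j)=e^{i\varphi_j(x_0)}$ for all $j$. Then
\begin{equation}
\|q-W\|_{L^2(x_0,x_0+1)}\le C\|s\|_{L^2(x_0,x_0+1)}
\end{equation}
\end{lemma}

\begin{proof}
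The angles $\varphi^W$ of $W$ solve \eqref{pruefer} with $q$ replaced by $W=Y(\varphi^W)$, and we may take $\varphi^W(x_0)=\varphi(x_0)$. Put $\theta=\max_j|\varphi_j-\varphi_j^W|$. By \eqref{lip}, $|q-W|\le|s|+\Lambda\theta$. Then \eqref{pruefer} and \eqref{sup} give
\begin{equation}
\theta(x)\le2\int_{x_0}^x\bigl(|s|+(\Lambda+\Gamma)\theta\bigr)
\end{equation}
and Gronwall's inequality finishes the proof.
\end{proof}

The last lemma of this section lets $N$ tend to infinity. Complex conjugation of the potential replaces $f_\pm(z)$ by $\overline{f_\pm(-\bar z)}$, so real potentials have spectrum symmetric about $0$. When dealing with them, we list mirror gaps consecutively and use only those $N$ for which $\fre_N$ is symmetric.

\begin{lemma}\label{L2.5}
The set $\bigcup_N\calT_N$ is uniformly bounded and uniformly equicontinuous. Locally uniform limits of $W_N\in\calT_N$, along sequences $N\to\infty$, lie in $\calT_\fre$. Every $V_0\in\calT_\fre$ is such a limit, with real $W_N$ if $V_0$ is real. If
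\begin{equation}\label{moments}
\sum_j\gamma_j|m_j|^k<\infty\quad\text{for every }k
\end{equation}
then derivatives of each order are uniformly bounded on $\bigcup_N\calT_N$.
\end{lemma}

\begin{proof}
Take $z_j=m_j$. By \eqref{lip}, \eqref{pruefer}, and \eqref{sup},
\begin{equation}
|W(x)-W(x')|\le\sum_j\Lambda_j\min\bigl(\pi,(2|m_j|+\Gamma)|x-x'|\bigr)
\end{equation}
which gives equicontinuity. If $W_N\to W$, the Weyl functions converge in the upper half-plane. They are bounded, so their boundary values converge weak-$*$, and $W$ is reflectionless on $\fre$. By strong resolvent convergence, no gap meets the spectrum of $W$.

Given $V_0$, let $W_N$ have the first $N$ entries of the divisor of $V_0$. Any limit point has the same product \eqref{prod} as $V_0$. It also has the same signs, because a point mass at a fixed point $\mu_j$ is not lost in a weak limit of positive measures. So every limit point is $V_0$. If $V_0$ is real, $W_N$ and $\overline{W_N}$ have the same divisor and so are equal.

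Under \eqref{moments}, each Laurent coefficient at infinity of $\log(F_\omega/r)$ is uniformly bounded. Taking $\omega=\pm1,\pm i$, we get the same for $P/r$ and $B/r$, and hence for $f_-$. The Riccati equation
\begin{equation}\label{ric}
f_-'=\overline W+2izf_--Wf_-^2
\end{equation}
expresses each derivative of $W$ as a polynomial in these coefficients and their conjugates.
\end{proof}

\section{Szeg\H{o} Limits near a Gap}\label{s3}

Throughout this section, $V\in\calT_N$, $u\in C_c^\infty(\bbR)$, and $q=V+u$. The symbols $\Psi^\pm,f_\pm,P,B$ refer to $V$ at the point $x$, and
\begin{equation}
\Delta=1-f_+f_-=\frac{2r}{P+r}
\end{equation}
For $z$ in the upper half-plane or in a gap, let $\Psi$ be the solution for $q$ that equals $\Psi^-$ to the left of the support of $u$. Then $f=\Psi_2/\Psi_1$ obeys $|f|\le1$, with equality for real $z$. The analog of the limit $p_n/\tilde p_n$ of \cite{CSZ} is
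\begin{equation}\label{H}
\lim_{x\to\infty}\frac{\Psi_1}{\Psi_1^-}=e^{H(z)},\qquad H(z)=\int_\bbR(qf-Vf_-)\,dx
\end{equation}
We separate the part of $H$ that is linear in $u$ by setting
\begin{equation}\label{ell}
\ell(z)=\int_\bbR\frac{uf_--\bar uf_+}\Delta\,dx=\int_\bbR\frac{uB-\bar uB^\#}{2r}\,dx,\qquad h=H-\ell
\end{equation}

Let us see where these objects are defined. To the right of the support of $u$, $\Psi=\tau\Psi^-+\tilde\tau\Psi^+$. If $M_q$ and $M_V$ are the transfer matrices across an interval containing the support, then
\begin{equation}
\tau(z)=\tr\left[\frac1{2r}\begin{pmatrix}r+P&-B^\#\\ B&r-P\end{pmatrix}M_V^{-1}M_q\right]
\end{equation}
with $P,B$ taken at its left endpoint. Indeed, the first factor is the projection onto $\Psi^-$ along $\Psi^+$. So $\tau$ and $\ell$ are analytic in the disk $|z-m_j|<\gamma_j/2$. A zero of $\tau$ is an eigenvalue for $q$, and so is real.

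Where $\tau\ne0$, the exponential dichotomy for $V$ shows that $f-f_-\to0$ exponentially as $x\to\infty$, locally uniformly in $z$. Thus $H$ is continuous up to those points of the gap where $\tau\ne0$, which we call regular, and $e^H=\tau$. At a regular point, \eqref{pruefer} shows that the continuous arguments of $f$ and $f_-$, chosen to agree near $-\infty$, obey
\begin{equation}\label{winding}
\lim_{x\to\infty}(\arg f-\arg f_-)=-2\Ima H\in2\pi\bbZ
\end{equation}
Hence $\tau$ is real on the gap. By \eqref{ell}, so is $\ell$.

\begin{theorem}\label{T3.1}
There is an absolute constant $L$ so that each of the following bounds holds at some regular point $z_j$ with $|z_j-m_j|<\gamma_j/4$:
\begin{align}
\gamma_j|h(z_j)|&\le CK_j^L\gamma_j^{2-p}\|u\|_p^p\label{hp}\\
\gamma_j|h(z_j)|&\le CK_j^L\biggl(\gamma_j\|u\|_2^2+\int_\bbR\frac{|\hat u(\xi)|^2\,d\xi}{1+(\xi+2m_j)^2}\biggr)\label{h2}
\end{align}
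\end{theorem}

We first prove such bounds at nonreal points. This requires keeping the Weyl functions away from the unit circle.

\begin{lemma}\label{L3.2}
If $|z-m_j|<\gamma_j/2$ and $y=\Ima z>0$, then for all $x$,
\begin{equation}\label{Omega}
1-|f_\pm(x,z)|\ge\Omega^{-1},\qquad\Omega=64K_j^3\gamma_j/y
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the middle half of the gap. For $t\in I$, put $\omega=\overline{f_-(t)}$. By \eqref{weyl},
\begin{equation}
\frac{1+\omega f_-}{1-\omega f_-}+\frac{1+\bar\omega f_+}{1-\bar\omega f_+}=\frac{2r}{F_\omega}
\end{equation}
The second term is regular at $t$, since $\Delta(t)\ne0$. Comparing residues and using \eqref{ratio},
\begin{equation}\label{res}
\frac{\gamma_j}{2K_j}\le\frac2{|\partial_zf_-(t)|}\le\gamma_jK_j
\end{equation}
So as $t$ crosses $I$, $f_-(t)$ moves monotonically along the circle through an angle of at least $1/K_j$. Given $z$, we can therefore choose $t$ with $|f_-(t)-f_-(z)|\ge1/(4K_j)$. The real part of a function with positive real part dominates the contribution of any one pole, so
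\begin{equation}
\frac{1-|f_-(z)|^2}{|1-\omega f_-(z)|^2}\ge\frac{\gamma_j}{2K_j}\,\frac y{|z-t|^2}\ge\frac y{2K_j\gamma_j}
\end{equation}
This proves \eqref{Omega} for $f_-$. The roles of $f_+$ and $f_-$ can be exchanged.
\end{proof}

In the next lemma, $X\lesssim X'$ means $X\le C\Omega^LX'$ for an absolute constant $L$.

\begin{lemma}\label{L3.3}
For $z$ as in Lemma~\ref{L3.2},
\begin{equation}\label{hy}
|h(z)|\lesssim y^{1-p}\|u\|_p^p,\qquad
|h(z)|\lesssim\|u\|_2^2+\frac1y\int_\bbR\frac{|\hat u(\xi)|^2\,d\xi}{1+(\xi+2m_j)^2}
\end{equation}
\end{lemma}

\begin{proof}
Following \cite{CSZ}, we pass to the frame of unperturbed solutions:
\begin{equation}
\Psi=g\begin{pmatrix}1&f_+\\ f_-&1\end{pmatrix}\begin{pmatrix}1\\ a\end{pmatrix},\qquad a=\frac{f-f_-}{1-ff_+}
\end{equation}
Since $|f|\le1$, \eqref{Omega} gives $|a|\le2\Omega$, however large $u$ is. It also gives $|\Delta|\ge\Omega^{-1}$. Substitution in \eqref{dirac} yields
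\begin{align}
\frac{g'}g&=-iz+Vf_-+\frac{uf_--\bar uf_+}\Delta+a\,\frac{u-\bar uf_+^2}\Delta\label{geq}\\
a'&=\lambda a+uG_1+\bar uG_2\label{aeq}
\end{align}
where
\begin{equation}
\lambda=2iz+\overline Vf_+-Vf_-,\qquad G_1=-\frac{(f_-+a)^2}\Delta,\qquad G_2=\frac{(1+af_+)^2}\Delta
\end{equation}
We have $\Psi_1/g=\Delta/(1-ff_+)$. The numerator and denominator stay in the right half-plane, so a continuous logarithm of this quotient vanishes at both $\pm\infty$. Thus \eqref{geq} implies
\begin{equation}\label{hform}
h=\int_\bbR a\,\frac{u-\bar uf_+^2}\Delta\,dx
\end{equation}

Every solution of \eqref{dirac} obeys
\begin{equation}
(|\Psi_1|^2-|\Psi_2|^2)'=2y(|\Psi_1|^2+|\Psi_2|^2)
\end{equation}
So $|\Psi_1^-|^2(1-|f_-|^2)$ grows, and $|\Psi_2^+|^2(1-|f_+|^2)$ decays, at an exponential rate of at least $2y$. As $\lambda$ is the logarithmic derivative of $\Psi_2^+/\Psi_1^-$, we conclude that
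\begin{equation}\label{duhamel}
a(x)=\int_{-\infty}^x\mathcal E(x,x')(uG_1+\bar uG_2)(x')\,dx',\qquad|\mathcal E(x,x')|\le\Omega e^{-2y(x-x')}
\end{equation}
where $\mathcal E(x,x')=\exp\int_{x'}^x\lambda$. Let $k(x)=e^{-2yx}$ for $x>0$ and $k(x)=0$ otherwise. Then
\begin{equation}
|a|\lesssim\min(1,k*|u|)\le(k*|u|)^{p-1}
\end{equation}
The first bound in \eqref{hy} follows from \eqref{hform} and the inequalities of H\"older and Young.

For the second, multiply $V$ and $u$ by $e^{2im_jx}$ and replace $z$ by $z-m_j$. This multiplies $f$, $f_\pm$, and $a$ by unimodular factors, and leaves $h$ and the formulas \eqref{geq}--\eqref{duhamel} unchanged. Now $|z|\le\Gamma$, so $\lambda$ is bounded by $C$. By \eqref{ric} and its analog for $f_+$, so are the $x$-derivatives of $f_\pm$. Hence
\begin{equation}\label{derivs}
|a'|\lesssim|a|+|u|,\qquad|G_1'|+|G_2'|\lesssim1+|u|
\end{equation}
Write the new $u$ as $w'+w$, with $w(x)=\int_{-\infty}^xe^{x'-x}u(x')\,dx'$. Then $\|w\|_2\le\|u\|_2$, and $\|w\|_2^2$ is the integral in \eqref{hy}. An integration by parts in \eqref{duhamel} gives $|a|\lesssim|w|+k*|w|+k*|wu|$. Since also $|a|\lesssim1$, the last term can be replaced by its square root. Therefore
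\begin{equation}
\|a\|_2\lesssim y^{-1}\|w\|_2+y^{-1/2}\|u\|_2
\end{equation}
Integrating by parts in \eqref{hform} and using \eqref{derivs}, we arrive at
\begin{equation}
|h|\lesssim\int_\bbR|w|(|a|+|u|)\,dx\lesssim y^{-1}\|w\|_2^2+\|u\|_2^2
\end{equation}
as claimed.
\end{proof}

These bounds blow up at the real axis, as they must, because $h$ is infinite at eigenvalues. To find a good real point, we combine an argument of Domar \cite{Do} with the one behind Kolmogorov's theorem on conjugate functions.

\begin{lemma}\label{L3.4}
Let $D$ be analytic in $|z|<2$ and real on $(-2,2)$. Suppose that $D=e^h$ in the upper half-disk, with $h$ analytic and $|h(z)|\le\beta(\Ima z)^{-L}$. Then there is $t\in(-1,1)$ with $D(t)\ne0$ and $|h(t+i0)|\le C_L\beta$.
\end{lemma}

\begin{proof}
We may suppose $\beta>0$. The function $v=\beta^{-1}\log^+|D|$ is subharmonic, and $v\le|\Ima z|^{-L}$ by reflection. On $|z|<\frac32$, put $\delta(z)=\frac32-|z|$ and $M=\sup\delta^Lv<\infty$. Average $v$ over the disk of radius $\delta/2$ about $z$. The part of that disk within $\eps\delta$ of $\bbR$ has relative area at most $3\eps$, and there $v\le M(2/\delta)^L$. So
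\begin{equation}
M\le\eps^{-L}+3\eps2^LM
\end{equation}
Taking $\eps$ small, we get $\Real h<C_L\beta$ on the upper half of the unit disk.

On that half-disk, $\psi=(C_L\beta-h)^{1/2}$ obeys $\Real\psi\ge|\psi|/\sqrt2$. It is continuous up to $(-1,1)$, apart from the finitely many zeros of $D$. The harmonic measure of $(-1,1)$ at $i/2$ is a positive constant, so the minimum principle gives $\inf_t|\psi(t)|\le C\Real\psi(i/2)$. The right side is at most a constant, depending on $L$, times $\beta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3.1}]
Apply Lemma~\ref{L3.4} to $D=\tau e^{-\ell}$ in the variable $4(z-m_j)/\gamma_j$, using either bound in \eqref{hy} and the value of $\Omega$ in \eqref{Omega}.
\end{proof}

\begin{remark}
If $V$ and $u$ are real, the $z_j$ can be chosen symmetric about $0$. For mirror gaps, use $h(-\bar z)=\overline{h(z)}$. If $0$ lies in a gap, then at $z=0$ the functions $f=f_-=-f_+$ are constant and equal to $\pm1$. So $0$ is regular and $h(0)=0$.
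\end{remark}

\section{Stability}\label{s4}

We begin with a finite gap background. Let $V$ be a solution of \eqref{nls} or \eqref{mkdv} from Theorem~\ref{T2.1}, and let $u_0\in C_c^\infty$, real in the case of \eqref{mkdv}. Then there is a global solution $q=V+u$ with $u(0)=u_0$ and $u\in C^1(\bbR;H^k)$ for all $k$.

This is standard, but we recall why. Local solutions come from the energy method. The functional
\begin{equation}
\int_\bbR\Bigl(|u_x|^2+|u|^2+|V+u|^4-|V|^4-4|V|^2\Real(\overline Vu)\Bigr)dx
\end{equation}
is comparable to $\|u\|_{H^1}^2+\|u\|_4^4$, and its time derivative is $O(\|u\|_2^2+\|u\|_3^3)$. So the $H^1$ norm is bounded on bounded time intervals, which suffices for NLS. For \eqref{mkdv}, take a polynomial conserved density $e_k=(\partial_x^kq)^2+\cdots$ and form
\begin{equation}
\int_\bbR\bigl(e_k(V+u)-e_k(V)-De_k(V)u\bigr)dx
\end{equation}
Its time derivative is $-\int De_k(V)\,\partial_x(6Vu^2+2u^3)\,dx$, which is again $O(\|u\|_2^2+\|u\|_3^3)$ after integration by parts. This bounds the $H^k$ norms inductively. The bounds depend on $V$ only through the sup norms of $V$ and finitely many of its derivatives.

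Choose nodes $z_j$ that are regular at $t=0$. Continue the solutions $\Psi(x,z_j)$ of Section~\ref{s3} in time by \eqref{lax}. They keep the property $|\Psi_1|=|\Psi_2|$, so $\varphi_j(t,x)$, $\eta_j(t,x)$, and $s(t,x)$ are defined as in Section~\ref{s2}.

\begin{theorem}\label{T4.1}
The norm $\|s(t)\|_2$ is independent of $t$. With $h$ computed at $t=0$,
\begin{equation}\label{sbound}
\|s(t)\|_2^2\le\|u_0\|_2^2+3\sum_j\gamma_jK_j^2|h(z_j)|
\end{equation}
\end{theorem}

\begin{proof}
For either equation, $\partial_t|q|^2=\partial_xJ_0$ with $J_0$ a polynomial in $q,q_x,q_{xx}$ and their conjugates. Since $\sum p_j\,d\varphi_j$ is closed, \eqref{square} gives
\begin{equation}\label{flux}
\partial_t|s|^2=\partial_xJ,\qquad J=J_0-2\sum_jc_j\partial_t\eta_j+\sum_jp_j\partial_t\varphi_j
\end{equation}
By \eqref{lax}, $J$ is a continuous function of $q,q_x,q_{xx}$, and the $e^{i\varphi_j}$. Use a superscript $V$ for the same quantities when $u=0$. Then $s^V=0$, so $J^V$ does not depend on $x$.

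At $t=0$, regularity of the nodes says that $e^{i\varphi_j}-e^{i\varphi_j^V}\to0$ as $|x|\to\infty$. The coefficients of \eqref{lax} for $q$ and $V$ are bounded, and their difference tends to $0$ as $|x|\to\infty$, both uniformly for bounded $t$. By Gronwall's inequality in $t$, the same is true of $e^{i\varphi_j}-e^{i\varphi_j^V}$, and hence of $J-J^V$. Integrating \eqref{flux} over $[0,t]\times[-X,X]$ and letting $X\to\infty$ proves conservation.

At $t=0$, subtract from \eqref{square} the same identity for $V$, and integrate. If $\Sigma$ is a primitive of $\sum p_j\,d\varphi_j$ on $\bbR^N$, we get
\begin{equation}\label{sumrule}
\begin{aligned}
\|s\|_2^2={}&\|u_0\|_2^2+2\Real\int_\bbR u_0\overline V\,dx-2\sum_jc_j\Real H(z_j)\\
&+\lim_{x\to\infty}\bigl(\Sigma(\varphi(x))-\Sigma(\varphi^V(x))\bigr)
\end{aligned}
\end{equation}
Here the linear terms cancel. Indeed, $\sum_jB(z_j)/\Pi'(z_j)=b=i\overline V$, so by \eqref{cp} and \eqref{ell},
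\begin{equation}
\sum_jc_j\ell(z_j)=\Ima\int_\bbR u_0\sum_j\frac{B(z_j)}{\Pi'(z_j)}\,dx=\Real\int_\bbR u_0\overline V\,dx
\end{equation}
Thus the second and third terms of \eqref{sumrule} add up to $-2\sum c_j\Real h(z_j)$. As $\ell(z_j)$ is real, \eqref{winding} bounds the last term by $2\sum\|p_j\|_\infty|\Ima h(z_j)|$. Now use \eqref{cpbound}.
\end{proof}

Take the nodes from Theorem~\ref{T3.1}. Under (b), we use \eqref{hp} and sum by \eqref{condb}. Under (a), the $K_j$ are bounded and the $m_j$ are uniformly separated, so
\begin{equation}
\sup_\xi\sum_j\frac1{1+(\xi+2m_j)^2}<\infty
\end{equation}
and we use \eqref{h2}. In both cases, the outcome is
\begin{equation}\label{uniform}
\|s(t)\|_2^2\le C\bigl(\|u_0\|_2^2+\|u_0\|_p^p\bigr)
\end{equation}
with $C$ independent of $N$, $V$, and $t$.

\begin{proof}[Proof of Theorem~\ref{T1.2}]
By Lemma~\ref{L2.5}, there are NLS solutions $V_N$, with values in $\calT_N$, such that $V_N(0)\to V_0$. They are uniformly bounded and equicontinuous in $x$. By the equation, their mollifications in $x$ are uniformly Lipschitz in $t$, so they are equicontinuous in $(t,x)$. Pass to a subsequence that converges locally uniformly. The limit, $V$, solves \eqref{nls} in the sense of distributions, and $V(t)\in\calT_\fre$.

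The perturbation should solve
\begin{equation}\label{ueq}
iu_t+u_{xx}=2|V+u|^2(V+u)-2|V|^2V
\end{equation}
The right side is $O(|u|+|u|^3)$, with Lipschitz constant $O(1+|u|^2)$. On a time interval of length $\delta$,
\begin{equation}
\||u|^3\|_{L^1L^2}\le\delta^{1/2}\|u\|_{L^4L^\infty}^2\|u\|_{L^\infty L^2}
\end{equation}
So the Strichartz contraction argument \cite{Ts} applies. Data of $L^2$ norm $n$ give a unique solution on an interval of length $\delta=c(1+n)^{-4}$, with norm at most $Cn$ in $L^\infty L^2\cap L^4L^\infty$. It depends continuously on the data and, by dominated convergence, on $V$ under bounded pointwise convergence.

Take $u_N(0)\in C_c^\infty$ converging to $u_0$ in $L^2\cap L^p$, and let $q_N=V_N+u_N$ be the smooth solutions. By \eqref{uniform}, the corresponding $s_N$ obey $\|s_N(t)\|_2^2\le S$ for some $S$ independent of $N$ and $t$. By \eqref{s} and \eqref{sup}, $|u_N-s_N|\le\Gamma$, and so
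\begin{equation}
|u_N|^3\le2\Gamma|u_N|^2+4|s_N|^2|u_N|
\end{equation}
The term $2|u|^2u$ in \eqref{ueq} does not affect the $L^2$ norm. Hence
\begin{equation}
\Bigl|\frac d{dt}\|u_N\|_2^2\Bigr|\le C\bigl(\|u_N\|_2^2+\|u_N\|_3^3\bigr)\le C\bigl(\|u_N\|_2^2+S\|u_N\|_\infty\bigr)
\end{equation}
Over an interval of length $\delta=c(1+n)^{-4}$ that starts with $\|u_N\|_2=n$, the change in $\|u_N\|_2^2$ is therefore at most
\begin{equation}
C(\delta n^2+S\delta^{3/4}n)\le C\delta(1+S)(1+n^2)
\end{equation}
By iteration, $\|u_N(t)\|_2$ grows at most exponentially in $|t|$, uniformly in $N$. We can thus apply the local theory finitely many times to cover any bounded time interval. It follows that $u$ is global and $u_N(t)\to u(t)$ in $L^2$ for each $t$.

Fix $t$ and $x$. Lemma~\ref{L2.4} gives comparison potentials in $\calT_N$, and by Lemma~\ref{L2.5} every subsequence of them has a limit point in $\calT_\fre$. Consequently,
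\begin{equation}\label{liminf}
\dist_x(q(t),\calT_\fre)\le C\liminf_{N\to\infty}\|s_N(t)\|_{L^2(x,x+1)}
\end{equation}
With \eqref{uniform}, this bounds the supremum over $x$. Squaring, integrating in $x$, and using Fatou's lemma gives \eqref{main}.
\end{proof}

For KdV, we need the corresponding fact about \eqref{mkdv}.

\begin{theorem}\label{T4.2}
Assume \eqref{moments} in addition to \emph{(a)} or \emph{(b)}. Let $V_0\in\calT_\fre$ and $u_0\in H^\infty\cap L^p$ be real. Then \eqref{mkdv} has a global solution with $q(0)=V_0+u_0$ which is bounded, together with all its derivatives, on bounded time intervals. It obeys both bounds of Theorem~\ref{T1.2}, with the distance taken to the real elements of $\calT_\fre$.
\end{theorem}

\begin{proof}
Approximate as before, with real $V_N$, and with real $u_N(0)\to u_0$ in $L^p$ and in every $H^k$. By Lemma~\ref{L2.5} and the bounds at the start of this section, a subsequence of the $q_N$ converges locally uniformly, with all derivatives, to a solution of the stated kind.

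Use symmetric nodes. The angles at $z_j$ and $-z_j$ are opposite modulo $2\pi$ at $t=0$, and they remain so because $\mathcal V(-z)=\overline{\mathcal V(z)}$. The potential $W$ of Lemma~\ref{L2.4} then has the same angles as $\overline W$. By Lemma~\ref{L2.2}, it is real. So \eqref{liminf} holds for the distance to the real elements, and we finish as before.
\end{proof}

\section{Examples}\label{s5}

It remains to check the hypotheses for the waves in Corollary~\ref{C1.3} and Theorem~\ref{T1.4}. We start with NLS.

\begin{example}\label{E5.1}
Let $V_0\in H^\sigma(\bbR/\bbZ)$ with $\sigma>\frac12$, and let $\fre$ be its spectrum. By Floquet theory, $V_0\in\calT_\fre$. The gaps can be labeled by integers so that $m_j-\pi j\to0$ and
\begin{equation}
\sum_j(1+|j|)^{2\sigma}\gamma_j^2<\infty
\end{equation}
(see \cite{DM,GK}). Closed gaps are discarded. Since $\sigma>\frac12$, (a) holds.

Every divisor is attained by a $1$-periodic potential isospectral to $V_0$ \cite{GG,GK}. As divisors determine potentials, $\calT_\fre$ is the periodic isospectral set. So the solution $V$ of Theorem~\ref{T1.2} is bounded and $1$-periodic. Such a solution is unique, by Duhamel's formula and Gronwall's inequality in $L^2(\bbR/\bbZ)$. This proves Corollary~\ref{C1.3}.
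\end{example}

To reach KdV, we use Miura's transformation. Suppose $Q_0$ has bounded derivatives of all orders and is reflectionless on its spectrum, $\frf$. For large $\kappa$, let $V_0=\psi'/\psi$, where $\psi$ is the solution of $\psi''=(Q_0+\kappa^2)\psi$ that decays at $-\infty$. Then
\begin{equation}
V_0'+V_0^2=Q_0+\kappa^2,\qquad\kappa/2\le V_0\le2\kappa
\end{equation}
For real $W$, the square of the Dirac operator is the direct sum of the Schr\"odinger operators with potentials $W^2\pm W'$, and these have the same nonzero spectrum. If $\Psi$ solves \eqref{dirac} for $W$, then $\psi=\Psi_1+\Psi_2$ obeys
\begin{equation}
-\psi''+(W'+W^2)\psi=z^2\psi,\qquad\frac{\psi'}\psi=W-iz\,\frac{\Psi_1-\Psi_2}{\Psi_1+\Psi_2}
\end{equation}
The second formula shows that the two notions of being reflectionless agree. Also, $0$ is not in the Dirac spectrum of $V_0$, since $V_0\ge\kappa/2$. Thus $V_0\in\calT_\fre$, where
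\begin{equation}\label{ekappa}
\fre=\{z\in\bbR:z^2-\kappa^2\in\frf\}
\end{equation}
Assume for the moment that this set obeys \eqref{moments} and either (a) or (b). Then each real $W\in\calT_\fre$ has bounded derivative, and $W'+W^2-\kappa^2\in\calT(Q_0)$.

To lift the perturbation, we solve $u_0'+2V_0u_0+u_0^2=U_0$, that is,
\begin{equation}\label{lift}
u_0=\mathcal K(U_0-u_0^2),\qquad(\mathcal Kg)(x)=\int_{-\infty}^xe^{-2\int_{x'}^xV_0}g(x')\,dx'
\end{equation}
The kernel is at most $e^{-\kappa(x-x')}$, and $\mathcal K(g')=g-2\mathcal K(V_0g)$. So $\mathcal K$ maps $H^{-1}$ to $L^2$ with norm $O(1)$, and $L^1$ to $L^2$ with norm $O(\kappa^{-1/2})$. It also maps $L^1$ and $L^p$ to $L^p$. Recall that $L^p\subset H^{-1}$ for $1\le p\le2$.

Given $M$, fix $\kappa$ so large that \eqref{lift} is a contraction on a ball in $L^2$ of radius $O(\|U_0\|_{H^{-1}})$. In the notation of Theorem~\ref{T1.4}, the fixed point obeys
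\begin{equation}
\|u_0\|_2^2+\|u_0\|_p^p\le C\|U_0\|^p
\end{equation}
where $C$ now depends on $M$ too. By \eqref{lift}, $u_0$ is bounded, and then the differential equation gives $u_0\in H^\infty$.

If $q$ is the solution from Theorem~\ref{T4.2}, then
\begin{equation}
Q(t,x)=(q_x+q^2)(t,x-6\kappa^2t)-\kappa^2
\end{equation}
solves \eqref{kdv} with $Q(0)=Q_0+U_0$ and is bounded on bounded time intervals. On a unit interval $I$, for real $W\in\calT_\fre$,
\begin{equation}
\|q_x+q^2-W'-W^2\|_{H^{-1}(I)}\le C\bigl(\|q-W\|_{L^2(I)}+\|q-W\|_{L^2(I)}^2\bigr)
\end{equation}
The two bounds of Theorem~\ref{T4.2} therefore imply \eqref{mainkdv}. The next two examples verify the assumption on \eqref{ekappa}, and so complete the proof of Theorem~\ref{T1.4}.

\begin{example}\label{E5.2}
Let $Q_0$ be smooth and periodic, say of period $1$. It is reflectionless on $\frf$ by Floquet theory. The $j$th gap of $\frf$ lies within a bounded distance of $\pi^2j^2$, and its length decays faster than any power of $j$ \cite{McT}. So \eqref{ekappa} has one gap about $0$ and rapidly shrinking gaps near the points $\pm\pi j$. Hence (a) and \eqref{moments} hold.
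\end{example}

\begin{example}\label{E5.3}
Fix $0<a_0<1$, $b_0>\nu$, and $0<\kappa_0\le1$. Let $\omega\in\bbR^\nu$ obey $|n\cdot\omega|\ge a_0|n|^{-b_0}$ for $n\in\bbZ^\nu\setminus\{0\}$, and let
\begin{equation}
Q_0(x)=\sum_{n\in\bbZ^\nu}\hat Q_ne^{2\pi i(n\cdot\omega)x},\qquad|\hat Q_n|\le\eps e^{-\kappa_0|n|}
\end{equation}
be real. For $\eps$ below a threshold depending on these parameters, the following facts are known from work of Damanik--Goldstein \cite{DG} and Damanik--Goldstein--Luki\'c \cite{DGL}; they are collected in \cite{BDGL}. The potential is reflectionless on $\frf$, and $\frf$ is homogeneous. The gaps, $G_n=G_{-n}$, are labeled by $n\ne0$. With $G_0=(-\infty,\inf\frf)$, there are positive constants $C_0,c,b$ so that
\begin{equation}
|G_n|\le C_0e^{-c|n|},\qquad\dist(G_n,G_0)\le C_0|n|^2,\qquad\dist(G_n,G_{n'})\ge c|n|^{-b}
\end{equation}
where the last bound is for distinct gaps with $|n'|\le|n|$.

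The set \eqref{ekappa} is locally diffeomorphic to $\frf$, so it has positive upper density at each of its points. Apart from the gap about $0$, it has two gaps for each $G_n$. They obey bounds of the same form, with new constants and with $b+1$ in place of $b$. This gives \eqref{moments}. For a gap with label $n$, splitting the product $K_j$ according to whether $|n'|\le|n|$ yields
\begin{equation}
\log K_j\le C+C\sum_{|n'|\le|n|}\log\bigl(1+Ce^{-c|n'|}|n|^{b+1}\bigr)\le C\log^{\nu+1}(2+|n|)
\end{equation}
Since the lengths decay exponentially, \eqref{condb} holds for every $p<2$.
\end{example}

\end{document}
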